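\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{claim}[theo]{Claim}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{rema}[theo]{Remark}
\newcommand{\gon}{\operatorname{gon}}
\newcommand{\res}{\operatorname{res}}
\newcommand{\per}{\operatorname{per}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\Kb}{\overline{\mathbb{K}}}

\title{On the gonality of curves in very general Prym varieties and Jacobians}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the least gonality of a curve in the Prym variety of a very general \'etale double cover of a curve of genus $g\geq 7$ lies between $g-\sqrt{g/2}$ and $g+1$, hence is asymptotic to the dimension. For a very general double cover with at least $2\sqrt g+8$ branch points, we show that it is exactly the gonality of the covering curve. We also prove that, in a very general Jacobian of genus $g\geq7$, every curve of gonality at most $g-\sqrt{g/2}$ is the Abel-Jacobi curve, up to translation and to multiplication and division by integers.
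\end{abstract}

\section{Introduction}

Let $A$ be a complex abelian variety of dimension $n$. The gonality of an irreducible curve is the least degree of a nonconstant map from its normalization to $\PP^1$, and we denote by $\gon(A)$ the least gonality of a curve in $A$. As curves can be translated, this is the covering gonality of $A$ in the sense of \cite{bdelu}. Its study begins with Pirola \cite{pirolakummer}, who showed that a very general abelian variety of dimension at least $3$ contains no hyperelliptic curve. Trigonal curves were excluded in dimension at least $4$ by Alzati and Pirola \cite{alzati}. Answering a question of \cite{bdelu}, Voisin \cite{voisingon} proved that $\gon(A)$ tends to infinity with $n$ when $A$ is very general, and Martin \cite{martin} obtained the bound $\gon(A)\geq 2n/3+1$. These last bounds concern the very general point of the whole moduli space. Since the gonality may drop under specialization, they give no information on Jacobians or Prym varieties of large dimension.

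For these two families, there is an obvious candidate for a curve of least gonality. Let $\widetilde C\rightarrow C$ be a connected double cover of a curve of genus $g$, with $2b\geq0$ branch points. Its Prym variety $P$ has dimension $g-1+b$, and the Abel-Prym map gives $\gon(P)\leq\gon(\widetilde C)$. The problem is to decide whether other curves in $P$ do better. The corresponding problem for the geometric genus has been studied in \cite{naranjopirola} for Prym varieties and in \cite{bardellipirola}, \cite{marcucci} for Jacobians, and upper bounds for the degree of irrationality in both cases are given in \cite{morettirojas}.

We solve the problem asymptotically for \'etale covers, and exactly as soon as there are about $2\sqrt g$ branch points.

\begin{theo}\label{theoprym}
Let $P$ be the Prym variety of a very general connected double cover $\widetilde C\rightarrow C$ with $2b$ branch points, where $C$ has genus $g\geq 7$. Then
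\begin{equation}\label{eqmain}
\min\Big\{\gon(\widetilde C),\ g+\frac{3b-\sqrt{b^2+8g}}{4}\Big\}\ \leq\ \gon(P)\ \leq\ \gon(\widetilde C).
\end{equation}
In particular:

(i) If the cover is \'etale, then $g-\sqrt{g/2}\leq\gon(P)\leq g+1$.

(ii) If $b\geq\sqrt g+4$, then $\gon(P)=\gon(\widetilde C)$.
\end{theo}

Thus a very general Prym variety of an \'etale cover has gonality $n+O(\sqrt n)$ in dimension $n$, whereas a Jacobian of dimension $n$ has gonality at most $(n+3)/2$.

\begin{rema}\label{remagon}{\rm One always has $\gon(\widetilde C)\leq 2\lfloor (g+3)/2\rfloor$. For a general \'etale cover, Aprodu and Farkas \cite{aprodufarkas} proved that $\gon(\widetilde C)$ is $g$ for $g$ even and $g+1$ for $g$ odd. If $b\geq3$, then $\widetilde C$ specializes to a curve having as a component a general double cover with six branch points, which has genus $2g+2$ and is Brill-Noether general \cite{devangelista}. The common value in (ii) is therefore $g+2$ for $g$ even, and $g+2$ or $g+3$ for $g$ odd.}
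\end{rema}

\begin{rema}{\rm We do not obtain the exact value of $\gon(P)$ for \'etale covers. We expect the equality $\gon(P)=\gon(\widetilde C)$ to hold for all $b$ when $g$ is large. The error term comes from the numerical assumption in Proposition \ref{propkey}.}
\end{rema}

Our second result concerns Jacobians. Here the Abel-Jacobi curve has gonality about $g/2$, and we show that there is essentially no other curve until almost twice this value.

\begin{theo}\label{theojac}
Let $C$ be a very general curve of genus $g\geq7$, embedded in $J(C)$ by an Abel-Jacobi map. Let $D\subset J(C)$ be an irreducible curve of gonality at most $g-\sqrt{g/2}$. Then there are nonzero integers $n_1,\,n_2$ such that $[n_1](D)$ is a translate of $[n_2](C)$, where $[n_i]$ denotes multiplication by $n_i$.
\end{theo}

\subsection{Strategy of the proofs}

Let $A$ be the Prym variety or the Jacobian, and let $X$ be $\widetilde C$ or $C$ accordingly. Suppose given a curve $D$, a nonconstant morphism $x:D\rightarrow A$ and a function $\tau$ on $D$ of degree $k\leq\dim A$. As $A$ is very general, these data deform with $X$, and we differentiate them along the moduli, as in Pirola's work \cite{pirolakummer}, \cite{pirolaaj}.

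Let $W$ be the space of holomorphic $1$-forms $\omega_0$ on $A$ such that $x^*\omega_0$ vanishes on a general fiber $\tau^{-1}(t)=\{q_1,\ldots,q_k\}$. For $\omega_0\in W$, the form $x^*\omega_0/(\tau-t)$ is holomorphic on $D$, and we can transfer it back to $A$. Comparing the Kodaira-Spencer maps of $D$ and $X$, we find that the result is $f\omega_0$, where $f$ is a rational function on $C$ independent of $\omega_0$. The fiber of $\tau$ thus determines a divisor on $C$, namely the polar divisor of $f$, whose degree is controlled by the Brill-Noether theorem.

A residue computation then gives linear relations between the derivatives of the points $x(q_i)$ and those of the images in $A$ of the poles of $f$. The coefficients of these relations vary with the moduli. The main step, Proposition \ref{propkey}, shows that the same relations hold between the points themselves. We restrict to a subvariety of the base where the coefficients are constant, and apply the Ax-Schanuel theorem of Bl\'azquez-Sanz, Casale, Freitag and Nagloo \cite{bcfn}. The technique of using this theorem to exclude a normal function with degenerate derivative is due to Voisin \cite[Section 3.2]{voisinpirola}, who treats derivatives of rank one and credits Baldi and Klingler for parts of the argument. Related results on the rank of the Betti map are proved in \cite{acz}, \cite{gao}. The statement that we need is Proposition \ref{proprank}.

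At this point $x(q_1)$ is a rational combination of points of $X$, which are permuted by the monodromy in $t$. We show in Proposition \ref{propreflection} that this group of signed permutations contains a reflection. For this we produce normal vector fields from the moduli, as in Clemens' method \cite{clemens}, and we use the Reid-Tai computation of ages, as in \cite{kollarlarsen}. Both theorems then follow by counting the elements of an orbit of a reflection group.

\section{A review of relative periods}\label{secreview}

Let $\mathcal Z\rightarrow Y$ be a family of compact Riemann surfaces over a complex manifold, let $Z$ be the fiber over a point $y$, and let $\xi\in T_yY$. For a holomorphic quadratic differential $Q$ on $Z$, we set
$$\langle\xi,Q\rangle_Z:=\int_Z\mu\cdot Q,$$
where $\mu$ is a Dolbeault representative of the Kodaira-Spencer class of $\xi$. If $\omega$ is a holomorphic section of the Hodge bundle and $\nabla$ is the Gauss-Manin connection, Griffiths' formula reads
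\begin{equation}\label{eqgriffiths}
\int_Z\nabla_\xi\omega\wedge\alpha=\langle\xi,\omega\alpha\rangle_Z\quad\text{for all }\alpha\in H^0(Z,K_Z).
\end{equation}
We will need the following classical variant for forms with poles.

\begin{lemm}\label{leresidue}
Let $p_1,\ldots,p_l$ be disjoint sections of $\mathcal Z\rightarrow Y$ such that $\omega$ vanishes to order at least $m_j$ along $p_j$. Assume that $\nabla_\xi\omega=0$. Then for any $\beta\in H^0(Z,K_Z(\sum m_jp_j))$,
$$\langle\xi,\omega\beta\rangle_Z=-2\pi i\sum_j\res_{p_j}(\beta)\ \partial_\xi\int_{p_1}^{p_j}\omega.$$
\end{lemm}

\begin{proof}
Lift $\xi$ to a $C^\infty$ vector field of type $(1,0)$ along $Z$, which is holomorphic near the points $p_j$ and tangent to the sections. The Lie derivative of $\omega$ along this field is a closed $1$-form on $Z$ representing $\nabla_\xi\omega$, and its $(0,1)$-part is $\mu\cdot\omega$. By assumption it equals $dh$ for a function $h$ on $Z$, and then
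$$\partial_\xi\int_{p_1}^{p_j}\omega=h(p_j)-h(p_1).$$
Near $p_j$, the form $dh$ is holomorphic and vanishes to order at least $m_j$. Hence $\res_{p_j}(h\beta)=h(p_j)\res_{p_j}(\beta)$. Stokes' formula gives
$$\langle\xi,\omega\beta\rangle_Z=\int_Z\overline\partial h\wedge\beta=-2\pi i\sum_j h(p_j)\res_{p_j}(\beta),$$
and we conclude because the residues of $\beta$ sum to zero.
\end{proof}

The \emph{monodromy group} of a local system will always mean the Zariski closure of the image of the fundamental group. By the theorem of the fixed part, a polarized abelian scheme with finite monodromy group is isotrivial. We will use the following standard fact twice.

\begin{lemm}\label{lenormal}
Let $Y\dashrightarrow Y'$ be a dominant rational map, with $Y$ smooth and irreducible. If a local system on $Y$ has connected monodromy group $\mathbf G$, then its monodromy group on a component of a general fiber is a normal subgroup of $\mathbf G$.
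\end{lemm}

\begin{proof}
Shrinking $Y$ and $Y'$ does not change $\mathbf G$, so we can assume that the map is a topological fibration. The image of the fundamental group of a component of a fiber is then normal in a subgroup of finite index of $\pi_1(Y)$. This subgroup has dense image in $\mathbf G$, since $\mathbf G$ is connected.
\end{proof}

An algebraic group is called \emph{sparse} in \cite{bcfn} if none of its proper analytic subgroups is Zariski dense. A connected linear group with perfect Lie algebra is sparse, because a Lie subalgebra and its algebraic hull have the same derived algebra \cite[II.7.9]{borel}.

\begin{theo}\label{theoAS}\cite[Theorem A]{bcfn}
Let $\mathbf P\rightarrow Y$ be an algebraic principal $\mathbf G$-bundle with a flat connection, whose Galois group is $\mathbf G$ and is sparse. Let $\Sigma\subset\mathbf P$ be an irreducible algebraic subvariety, and let $U$ be an irreducible analytic subvariety of the intersection of $\Sigma$ with a horizontal leaf. If
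$$\dim\Sigma<\dim U+\dim\mathbf G,$$
then the image of $U$ in $Y$ is contained in an algebraic subvariety on which the Galois group of the connection is a proper subgroup of $\mathbf G$.
\end{theo}

Our connections have regular singularities, so that the Galois group is the monodromy group.

Let now $\mathcal A\rightarrow M$ be a polarized abelian scheme of relative dimension $n$ over a smooth irreducible complex variety. Its \emph{number of moduli} is the dimension of the image of $M$ in the moduli space. Let $\mathcal W$ be the total space of an algebraic subbundle of rank $w\geq1$ of the Hodge bundle, and let $H$ be the first cohomology group of a fiber of $\mathcal A$, with complex coefficients. Locally on $M$, we have the period map
$$\per:\mathcal W\rightarrow H.$$
We say that a tangent vector to $\mathcal W$ is \emph{isoperiodic} if it lies in the kernel of $d\per$. A section $y\in\mathcal A(M)$ defines locally the function
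$$z_y:\mathcal W\rightarrow\CC,\qquad z_y(\omega)=\int_0^y\omega.$$
Changing the path of integration adds to $z_y$ a linear function of $\per$. The restriction of $dz_y$ to isoperiodic vectors is therefore well defined and additive in $y$. By linearity, $dz_\lambda$ is defined on isoperiodic vectors for any $\lambda\in\mathcal A(M)\otimes\CC$.

\begin{prop}\label{proprank}
Assume that the monodromy group of $\mathcal A\rightarrow M$ is ${\rm Sp}(H)$, and that there is a nonzero $\lambda\in\mathcal A(M)\otimes\CC$ such that $dz_\lambda$ vanishes on all isoperiodic vectors. Then $\mathcal A\rightarrow M$ has at most $2n-w$ moduli.
\end{prop}

\begin{proof}
Write $\lambda=\sum\lambda_jy_j$, where the sections $y_j$ are independent over $\mathbb Z$. After shrinking $M$, the zero section and the $y_j$ are disjoint. Let $\mathbb E^\vee$ be the local system of relative homology classes of complex $1$-chains in the fibers whose boundary is a multiple of $\sum\lambda_j(\{y_j\}-\{0\})$. Its dual is an extension
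\begin{equation}\label{eqext}
0\rightarrow\CC\rightarrow\mathbb E\rightarrow H\rightarrow0.
\end{equation}
The corresponding flat bundle is a quotient of the de Rham cohomology of the fibers relative to the sections, so it is algebraic with regular singularities. Integration defines an algebraic section $\phi$ of its pull-back to $\mathcal W$. In flat coordinates, $\phi=(\per,z_\lambda)$.

\begin{claim}\label{claimgroup}
The monodromy group $\mathbf G$ of $\mathbb E$ is $H^\vee\rtimes{\rm Sp}(H)$.
\end{claim}

We assume the claim for the moment. The group $\mathbf G$ is then connected with perfect Lie algebra, and it acts transitively on $(H\setminus\{0\})\times\CC$. Its proper normal algebraic subgroups have finite image in ${\rm Sp}(H)$: a normal subgroup with infinite image surjects onto ${\rm Sp}(H)$, and then contains $H^\vee$ by taking commutators.

Let $Y\subset\mathcal W$ be a dense affine open set, disjoint from the zero section, on which $\nabla\phi$ has constant rank. The kernel $\mathcal F$ of $\nabla\phi$ is an algebraic foliation on $Y$. By assumption $\mathcal F=\ker d\per$, so its leaves have codimension at most $2n$. Let $\mathbf P\rightarrow Y$ be the flat principal $\mathbf G$-bundle of frames of $\mathbb E$. Taking the coordinates of $\phi$ gives an equivariant morphism
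$$\mathbf P\rightarrow(H\setminus\{0\})\times\CC,$$
all of whose fibers have dimension $\dim Y+\dim\mathbf G-2n-1$. The horizontal lift $U$ of a germ of leaf of $\mathcal F$ is contained in a component $\Sigma$ of such a fiber, and $\dim U\geq\dim Y-2n$. Theorem \ref{theoAS} thus applies, and the monodromy group of $\mathbb E$ on the Zariski closure of the leaf is a proper subgroup of $\mathbf G$.

By \cite[Theorem 1.4]{bonnet}, the Zariski closures of the very general leaves of an algebraic foliation are the very general fibers of a rational map. Lemma \ref{lenormal} shows that the subgroup above is normal, so it has finite image in ${\rm Sp}(H)$. Hence $\mathcal A$ is isotrivial along the leaves. At a general point of $Y$, the differential of the moduli map therefore vanishes on $\mathcal F$. It also vanishes on the $w$-dimensional tangent space to the fiber of $\mathcal W\rightarrow M$. This space meets $\mathcal F$ trivially, because $\per$ is linear and injective on the fibers. The moduli map thus has rank at most $2n-w$.
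\end{proof}

\begin{proof}[Proof of Claim \ref{claimgroup}]
The group $\mathbf G$ is contained in $H^\vee\rtimes{\rm Sp}(H)$ and surjects onto ${\rm Sp}(H)$, so $\mathbf G\cap H^\vee$ is $0$ or $H^\vee$. In the first case, $\mathbf G$ is reductive and (\ref{eqext}) splits. This means that $\sum\lambda_j[y_j]=0$, where $[y_j]\in H^1(M,H^\vee)$ is the class of the extension defined by $y_j$. These classes are rational, so some nontrivial integral combination $y$ of the $y_j$ has $[y]=0$. The extension of $\QQ$ by $H^\vee_\QQ$ defined by $y$ then has a unique flat splitting. By the theorem of the fixed part for variations of mixed Hodge structure (see \cite{andre}), it is a splitting of mixed Hodge structures at every point. Hence $y$ is torsion, which is a contradiction.
\end{proof}

\section{Proof of Theorem \ref{theoprym}}

The proof for Prym varieties uses a statement about Jacobians, so we treat the following two cases together. In both, $C$ has genus $g\geq7$, and we put $c:=\lfloor(g+3)/2\rfloor\geq5$.

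\medskip
\noindent\emph{Case} (P). The map $\varphi:X=\widetilde C\rightarrow C$ is a double cover with involution $\iota$ and $2b$ branch points, and $A$ is its Prym variety. Writing $\varphi_*\mathcal O_X=\mathcal O_C\oplus\eta^{-1}$, we set $L=K_C\otimes\eta$, $n=g-1+b$, $N=3g-3+2b$ and $\epsilon=0$.

\medskip
\noindent\emph{Case} (J). We have $X=C$, the maps $\varphi$ and $\iota$ are the identity, and $A=J(C)$. We set $L=K_C$, $n=g$, $N=3g-3$ and $\epsilon=1$.

\medskip
In both cases $K_X=\varphi^*L$, $\dim A=n$, and
\begin{equation}\label{eqnumerics}
\deg L=n+g-1-\epsilon,\qquad N-n=\deg L-\epsilon.
\end{equation}
We identify $H^1(A)$ with $H^1(X)$ in case (J), and with its anti-invariant part in case (P). The space of holomorphic $1$-forms on $A$ is then $V:=H^0(C,L)\subset H^0(X,K_X)$.

Let $S$ be a smooth irreducible variety, \'etale over the moduli stack of curves or of double covers. It has dimension $N$, and $T_sS=H^1(X_s,T_{X_s})^\iota$ is dual to the space of invariant quadratic differentials. We freely replace $S$ by an irreducible variety \'etale over it. We use three known facts.

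\begin{enumerate}
\item[(a)] The map from $S$ to the moduli space of polarized abelian varieties is generically finite, by the Torelli theorem and by \cite{beauville}, \cite{marcuccipirola}. We assume that it is quasi-finite.
\item[(b)] The monodromy group of the family of abelian varieties over $S$ is ${\rm Sp}(2n)$. This is classical in case (J). In case (P), the derived generic Mumford-Tate group is ${\rm Sp}(2n)$ by \cite{biswas}. The identity component of the monodromy group is normal in it by \cite{andre}, and nontrivial by (a).
\item[(c)] On the general curve $C$, a line bundle of degree $e$ with at least $w\geq1$ independent sections satisfies $w(g-e+w-1)\leq g$, see \cite{griffithsharris}. In particular, $C$ has no pencil of degree less than $c$.
\end{enumerate}

From now on, $C$, $X$ and $A$ denote the geometric generic fibers over $F:=\overline{\CC(S)}$. It suffices to prove the theorems over $F$. Indeed, the moduli stacks are defined over $\overline\QQ$, so a very general fiber is identified with the geometric generic fiber by an isomorphism of fields $\CC\cong F$.

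Let $\KK:=F(t)$ and $G:={\rm Gal}(\Kb/\KK)$. We call a $\Kb$-point \emph{constant} if it is defined over $F$. The space $A(\Kb)_\QQ:=A(\Kb)\otimes\QQ$ is a union of finite dimensional representations of finite quotients of $G$. Its invariant part is $A(F)_\QQ$, since $A$ contains no rational curve. For $p\in X(\Kb)$, we define $a(p)\in A(\Kb)_\QQ$ by
$$a(p)=\tfrac12[p-\iota p]\ \text{ in case (P)},\qquad a(p)=\Big[p-\frac{K_C}{2g-2}\Big]\ \text{ in case (J)}.$$
Note that
\begin{equation}\label{eqorbit}
\text{the $G$-orbit of a nonconstant point of $C(\Kb)$ has at least $c$ elements,}
\end{equation}
because the sum of its points is a nonconstant family of divisors parameterized by $\PP^1$.

\subsection{The equation $x_*\beta_{\omega_0}=f\omega_0$}

This subsection is devoted to the following statement, which says that a representation of small dimension in $A(\Kb)_\QQ$ comes from a small number of points of $X$.

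\begin{prop}\label{propkey}
Let $\Lambda\subset A(\Kb)_\QQ$ be a nontrivial irreducible $G$-submodule of dimension $r<n$, and let $w_0:=n-r$. Assume that
\begin{equation}\label{eqcondition}
2w_0-\frac g{w_0}>b\ \text{ in case (P)},\qquad 2w_0-\frac g{w_0}>2\ \text{ in case (J)}.
\end{equation}
Then there is a finite $G$-stable set $B\subset C(\Kb)$, with
$$|B|\leq r+\frac g{w_0}-\epsilon\quad\text{and}\quad|B|<\deg L,$$
such that $\Lambda$ is contained in the span of the elements $a(p)$, $p\in\varphi^{-1}(B)$.
\end{prop}

Since $N-n$ equals $2n-b$ in case (P) and $2n-3$ in case (J), assumption (\ref{eqcondition}) is equivalent to
\begin{equation}\label{eqroom}
2r+\frac g{w_0}-\epsilon<N-n.
\end{equation}

Choose a point of $A(\Kb)$ whose class is a nonzero element of $\Lambda$. Its field of definition is the function field of a smooth projective curve $D$ over $F$, which comes with morphisms
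$$\tau:D\rightarrow\PP^1,\qquad x:D\rightarrow A.$$
Let $q_1,\ldots,q_k\in D(\Kb)$ be the points where $\tau=t$. The points $x_i:=x(q_i)$ are the conjugates of our point, so they span $\Lambda$. The morphism $x$ is nonconstant, because $\Lambda$ is nontrivial.

For $\omega\in V\otimes_F\KK$, we consider the form
$$\beta_\omega:=\frac{x^*\omega}{\tau-t}$$
on $D_\KK$. It has at most simple poles at the $q_i$ and no other pole, and its residues are
$$v_i(\omega):=\res_{q_i}\beta_\omega=\omega\Big(\frac{dx_i}{dt}\Big).$$
Let $W\subset V\otimes_F\KK$ be the space of those $\omega$ for which $\beta_\omega$ is holomorphic. We put $w:=\dim W$ and $\rho:=n-w$.

\begin{lemm}\label{lerho}
One has $1\leq\rho\leq r$, hence $w\geq w_0$. The linear map
$$V\otimes_F\Kb\rightarrow\Lambda\otimes_\QQ\Kb,\qquad\omega\mapsto\sum_ix_i\otimes v_i(\omega)$$
has rank $\rho$.
\end{lemm}

\begin{proof}
The map $\omega\mapsto(v_i(\omega))_i$ has rank $\rho$, and it is nonzero because $x$ is nonconstant. The surjection $\QQ^k\rightarrow\Lambda$ given by the $x_i$ identifies $\Lambda^\vee$ with a subspace of $\QQ^k$. As $y\mapsto\omega(dy/dt)$ is additive on $A(\Kb)$, the vector $(v_i(\omega))_i$ lies in $\Lambda^\vee\otimes\Kb$, so that $\rho\leq r$. Finally, the composite $\Lambda^\vee\rightarrow\QQ^k\rightarrow\Lambda$ is an isomorphism, because the standard quadratic form on $\QQ^k$ is positive definite.
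\end{proof}

We spread $D$, $x$ and $\tau$ over $S$. On each fiber, let $x_*:H^1(D)\rightarrow H^1(A)$ be the adjoint of $x^*$ for the intersection forms of $D$ and $X$. This is a morphism of rational Hodge structures, so it is induced by an element of ${\rm Hom}(A,J(D))_\QQ$. In particular it gives a map $x_*:H^0(D,K_D)\rightarrow V$ defined over $F$. Since $x^*$ is flat, formula (\ref{eqgriffiths}) applied to $D$ and to $X$ gives
\begin{equation}\label{eqadjoint}
\langle\xi,x^*\omega\cdot\alpha\rangle_D=\langle\xi,\omega\cdot x_*\alpha\rangle_X
\end{equation}
on the fibers over $s$, for all $\xi\in T_sS$, $\omega\in V_s$ and $\alpha\in H^0(D_s,K_{D_s})$.

\begin{lemm}\label{lef}
There is a rational function $f\in\KK(C)$ such that $x_*\beta_{\omega_0}=f\omega_0$ for all $\omega_0\in W$. Its polar divisor $\Delta$ satisfies
\begin{equation}\label{eqdegree}
W\subset H^0(C_\KK,L(-\Delta)),\qquad\deg\Delta\leq r+\frac g{w_0}-\epsilon.
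\end{equation}
Moreover, at a general point $(s,t)\in S\times\mathbb A^1$, one has
\begin{equation}\label{eqcompare}
\langle\xi,x^*\omega_0\cdot\beta_\omega\rangle_D=\langle\xi,\omega_0\cdot f\omega\rangle_X
\end{equation}
for all $\xi\in T_sS$, $\omega_0\in W_{s,t}$ and $\omega\in V_s$.
\end{lemm}

\begin{proof}
We have $x^*\omega_0\cdot\beta_\omega=x^*\omega\cdot\beta_{\omega_0}$, and $\beta_{\omega_0}$ is holomorphic. Hence (\ref{eqadjoint}) gives
\begin{equation}\label{eqswap}
\langle\xi,x^*\omega_0\cdot\beta_\omega\rangle_D=\langle\xi,\omega\cdot x_*\beta_{\omega_0}\rangle_X.
\end{equation}
If $\omega$ also belongs to $W$, the left hand side is symmetric in $\omega$ and $\omega_0$. An invariant quadratic differential is determined by its pairing with $T_sS$, so we get
$$\omega\cdot x_*\beta_{\omega_0}=\omega_0\cdot x_*\beta_\omega\quad\text{for }\omega,\,\omega_0\in W.$$
The ratio $f:=x_*\beta_{\omega_0}/\omega_0$ of two sections of $L$ is thus independent of the choice of $0\neq\omega_0\in W$, and (\ref{eqswap}) becomes (\ref{eqcompare}).

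As $f\omega_0$ is a holomorphic section of $L$, every $\omega_0\in W$ vanishes on $\Delta$. Applying (c) to $L(-\Delta)$ and using (\ref{eqnumerics}), we get
$$\deg\Delta\leq\deg L-g+1-w+\frac gw=\rho+\frac gw-\epsilon,$$
which implies (\ref{eqdegree}) by Lemma \ref{lerho}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{propkey}]
Let $B$ be the support of $\Delta$, which may a priori be empty. By (\ref{eqdegree}) and (\ref{eqroom}), we have
\begin{equation}\label{eqroombis}
r+|B|<N-n\leq\deg L,
\end{equation}
so $B$ satisfies the two required bounds. Let $\Gamma'$ be the span of the $a(p)$ for $p\in\varphi^{-1}(B)$. It is a $G$-module of dimension at most $|B|$. We set $\Gamma:=\Lambda+\Gamma'$.

Choose an irreducible variety $M$, \'etale over $S\times\mathbb A^1$, over which the $q_i$ give disjoint sections of the family of curves $D$, and the points of $\varphi^{-1}(B)$ give disjoint sections of the family of curves $X$. Let $\mathcal A\rightarrow M$ be the family of abelian varieties, so that $\Gamma\subset\mathcal A(M)_\QQ$, and let $\mathcal V$ be its Hodge bundle. After shrinking $M$, the space $W$ defines a subbundle $\mathcal W\subset\mathcal V$, and the conclusions of Lemmas \ref{lerho} and \ref{lef} hold at every point $m\in M$. We define a morphism $\psi:\mathcal V\rightarrow\Gamma\otimes\CC$, linear on the fibers, by
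\begin{equation}\label{eqpsi}
\psi_m(\omega):=\sum_iv_i(\omega)\,x_i-\sum_{p\in\varphi^{-1}(B)}\res_p(f\omega)\,a(p).
\end{equation}
Here the coefficients are complex numbers computed at the point $m$, while $x_i$ and $a(p)$ are elements of the fixed vector space $\Gamma$. We can assume that $\psi_m$ has constant rank. It lifts to a map with values in $(\Lambda\oplus\Gamma')\otimes\CC$, which has rank at least $\rho$ by Lemma \ref{lerho}. Therefore
\begin{equation}\label{eqcorank}
\dim{\rm Coker}\,\psi_m\leq r+|B|-\rho.
\end{equation}

\begin{claim}\label{claimiso}
Let $m\in M$ and $\lambda\in{\rm Im}\,\psi_m$. Then $dz_\lambda$ vanishes on the isoperiodic vectors at every point of $\mathcal W$ lying over $m$.
\end{claim}

Assuming the claim, we show that $\psi=0$. Suppose the contrary. Choose a very general point of $\mathcal V$, let $\lambda\neq0$ be the value of $\psi$ at this point, and let $M'$ be the component of $\psi^{-1}(\lambda)$ containing it. The variety $M'$ is smooth of dimension at least $\dim M+n-\dim\Gamma$, and the fibers of $M'\rightarrow M$ have dimension at most $n-{\rm rank}\,\psi_m$. By (\ref{eqcorank}), the image of $M'$ in $M$ has codimension at most $r+|B|-\rho$, and so does its image in $S$. By (a) and (\ref{eqroombis}), the number of moduli of $\mathcal A$ over $M'$ is at least
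$$N-r-|B|+\rho\ >\ n+\rho\ =\ 2n-w.$$
In particular $\mathcal A$ is not isotrivial over $M'$. Its monodromy group over $M'$ is thus infinite, and it is normal in ${\rm Sp}(2n)$ by (b) and Lemma \ref{lenormal}, so it equals ${\rm Sp}(2n)$. As the image of $M'$ contains a very general point of $M$, the map $\Gamma\rightarrow\mathcal A(M')_\QQ$ is injective, and $\lambda$ remains nonzero in $\mathcal A(M')\otimes\CC$. Finally, Claim \ref{claimiso} shows that $dz_\lambda$ vanishes on all isoperiodic vectors of $\mathcal W\times_MM'$. This contradicts Proposition \ref{proprank}.

Hence $\psi=0$. Since $\rho\geq1$, the first sum in (\ref{eqpsi}) is nonzero for some $\omega$, so $\Lambda\otimes\CC$ and $\Gamma'\otimes\CC$ have a nonzero intersection. Thus $\Lambda\cap\Gamma'\neq0$, and $\Lambda\subset\Gamma'$ by irreducibility.
\end{proof}

\begin{proof}[Proof of Claim \ref{claimiso}]
Write $\lambda=\psi_m(\omega)$, and let $\xi$ be an isoperiodic vector at $\omega_0\in\mathcal W_m$. We pull back the two families of curves to $\mathcal W$. The tautological form on $X$ vanishes along $\varphi^*\Delta$, the corresponding form on $D$ vanishes along the sections $q_i$, and both are killed by $\nabla_\xi$. Up to linear functions of the periods, we have
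$$\int_{q_1}^{q_i}x^*\omega_0=z_{x_i}-z_{x_1},\qquad\int_{p'}^p\omega_0=z_{a(p)}-z_{a(p')},$$
where in case (P) we use the anti-invariance of $\omega_0$. We apply Lemma \ref{leresidue} to $\beta_\omega$ on $D$ and to $f\omega$ on $X$. As the residues of each form sum to zero, we obtain
\begin{align*}
\langle\xi,x^*\omega_0\cdot\beta_\omega\rangle_D&=-2\pi i\sum_iv_i(\omega)\,dz_{x_i}(\xi),\\
\langle\xi,\omega_0\cdot f\omega\rangle_X&=-2\pi i\sum_p\res_p(f\omega)\,dz_{a(p)}(\xi).
\end{align*}
The left hand sides are equal by (\ref{eqcompare}), so $dz_\lambda(\xi)=0$.
\end{proof}

We record two consequences of case (J).

\begin{coro}\label{corojac}
In case (J), every nontrivial irreducible submodule of $J(C)(\Kb)_\QQ$ has dimension at least $c-1$. In particular, a curve with a nonconstant morphism to $J(C)$ has gonality at least $c$.
\end{coro}

\begin{proof}
If $r\leq c-2$, then $w_0\geq(g+1)/2$, so $g/w_0<2$ and (\ref{eqcondition}) holds. Proposition \ref{propkey} gives $|B|<r+1<c$. By (\ref{eqorbit}), all the points of $B$ are constant, and $\Lambda$ is trivial, a contradiction. A curve with a map of degree $k$ to $\PP^1$ and a nonconstant morphism to $J(C)$ gives a point whose conjugates span a nontrivial quotient of a permutation module of dimension $k$. Its nontrivial summands have dimension at most $k-1$, so $k\geq c$.
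\end{proof}

By specialization, the last assertion remains true over any algebraically closed extension of the base field. We can thus use it for $J(C)$ in case (P) as well.

\begin{coro}\label{coroblocks}
In both cases, let $O\subset C(\Kb)$ be the orbit of a nonconstant point. If $G$ preserves a partition of $O$ into $l\geq2$ blocks of size $m\geq2$, then $|O|\geq2c$.
\end{coro}

\begin{proof}
The stabilizer of a block defines a curve $D'$ of degree $l$ over $\PP^1$, and the sum of the points of this block defines a nonconstant morphism $D'\rightarrow C^{(m)}$. If the induced morphism $D'\rightarrow{\rm Pic}^m(C)$ is constant, then $C$ has a pencil of degree at most $m$, so $m\geq c$. Otherwise $l\geq c$ by Corollary \ref{corojac}.
\end{proof}

\subsection{Reflections in the monodromy group}

Let $O\subset C(\Kb)$ be the orbit of a nonconstant point, and let $d:=|O|$. We denote by $E_O$ the $\QQ$-vector space generated by symbols $e_p$, $p\in\varphi^{-1}(O)$, subject in case (P) to the relations $e_{\iota p}=-e_p$. Choosing one point $p_i$ of $X$ over each point of $O$ gives a basis $e_1,\ldots,e_d$, on which $G$ acts by signed permutations. Let $G_O$ be the image of $G$ in ${\rm GL}(E_O)$. A \emph{reflection} is an element whose fixed space is a hyperplane.

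\begin{prop}\label{propreflection}
If $d\leq\deg L+1$, then $G_O$ contains a reflection.
\end{prop}

\begin{proof}
Let $Z\rightarrow\PP^1$ be the Galois cover with group $G_O$. The points $p_i$ are nonconstant morphisms $Z\rightarrow X$, and
$$\mathbf p=(p_1,\ldots,p_d):Z\rightarrow X^d$$
is equivariant, where the signs act on $X^d$ through $\iota$. We spread these data over $S$, obtaining families $\mathcal Z$ and $\mathcal X$. For the rest of this proof, $Z$, $X$ and $C$ are the fibers over a general point $s\in S$.

Let $y\in C$ be a point which is not a branch point of $\varphi$. Choose a nonzero invariant section of $T_X(\varphi^*y)/T_X$. Its coboundary in $H^1(X,T_X)^\iota=T_sS$ is a Schiffer variation. It follows that there is a unique meromorphic section $\theta_y$ of $T_{\mathcal X}|_X$ with this polar part whose projection to $T_sS$ is a constant vector $\xi_y$. The section $\theta_y$ is invariant under $\iota$, it has simple poles exactly at $\varphi^{-1}(y)$, and it can be chosen to depend holomorphically on $y$, locally on $C$.

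If $\widehat\xi_y$ is a local holomorphic lift of $\xi_y$ to $T_{\mathcal Z}|_Z$, then
$$\nu_y:=\big(dp_i(\widehat\xi_y)-\theta_y\circ p_i\big)_{1\leq i\leq d}$$
is a local meromorphic section of $\mathbf p^*T_{X^d}$, well defined modulo $d\mathbf p(T_Z)$. Given $y_1,\ldots,y_{d-1}\in C$, the product
$$\Phi:=d\mathbf p\wedge\nu_{y_1}\wedge\ldots\wedge\nu_{y_{d-1}}$$
is therefore a global meromorphic section of $K_Z\otimes\mathbf p^*K_{X^d}^{-1}$. Put $\delta:=\sum_i\deg(\varphi\circ p_i)$. This line bundle has degree $\deg K_Z-\delta\deg L$. The poles of $\Phi$ are bounded by the divisor $\sum_{i,j}(\varphi\circ p_i)^*y_j$, which has degree $(d-1)\delta$.

We can arrange that $\Phi\neq0$. Indeed, choose $z_0\in Z$ such that the points $\varphi(p_i(z_0))$ are distinct and are not branch points, and such that $dp_d\neq0$ at $z_0$. When $y_j$ tends to $\varphi(p_j(z_0))$, the $j$-th component of $\nu_{y_j}(z_0)$ tends to infinity while the others stay bounded. So $\Phi(z_0)\neq0$ for $(y_1,\ldots,y_{d-1})$ in a nonempty open set. We choose the $y_j$ in this open set, and away from the images under the maps $\varphi\circ p_i$ of the ramification points of $Z\rightarrow\PP^1$.

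Suppose now that $G_O$ contains no reflection. Let $z\in Z$ be a ramification point, of index $m_z$. We claim that $\Phi$ vanishes at $z$ to order at least $m_z-1$. Let $\sigma$ generate the stabilizer of $z$, and let $u$ be a local coordinate with $u\circ\sigma=\zeta u$, where $\zeta$ is a primitive $m_z$-th root of unity. Write the eigenvalues of $\sigma$ on $T_{\mathbf p(z)}X^d$ as $\zeta^{\alpha_1},\ldots,\zeta^{\alpha_d}$, with $0\leq\alpha_i<m_z$. These are also the eigenvalues of $\sigma$ on $E_O$. This is checked on each cycle of the signed permutation $\sigma$, using the fact that $\iota$ acts by $-1$ on the tangent line at a ramification point of $\varphi$. The eigenvalues are thus stable under inversion, and at least two of them differ from $1$. Hence
$$\sum_i\alpha_i=\frac{m_z}2\,\#\{i:\alpha_i\neq0\}\geq m_z.$$
By averaging, we can choose the lifts $\widehat\xi_{y_j}$ near $z$ to be invariant under $\sigma$. Then $d\mathbf p(u\,\partial/\partial u)$ and the $\nu_{y_j}$ are invariant holomorphic sections of $\mathbf p^*T_{X^d}$ near $z$. In a local frame of eigenvectors, the $i$-th coordinate $h$ of an invariant section satisfies $h(\zeta u)=\zeta^{\alpha_i}h(u)$, so it is divisible by $u^{\alpha_i}$. It follows that $u\Phi$ vanishes to order at least $\sum\alpha_i\geq m_z$, which proves the claim.

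Counting the zeros and poles of $\Phi$, we now get
$$\deg K_Z-\delta\deg L\geq\sum_z(m_z-1)-(d-1)\delta.$$
By the Hurwitz formula, $\deg K_Z=-2|G_O|+\sum_z(m_z-1)$. Thus
$$(d-1-\deg L)\,\delta\geq2|G_O|>0,$$
which contradicts the assumption on $d$.
\end{proof}

\subsection{End of the proof of Theorem \ref{theoprym}}

Both theorems will be deduced from the following result, which holds in cases (P) and (J).

\begin{prop}\label{propdominate}
Let $D$ be a smooth projective connected curve over $F$, with a nonconstant morphism $x:D\rightarrow A$ and a morphism $\tau:D\rightarrow\PP^1$ of degree $k$. Assume that $k<2c$, that $k\leq n$, and that (\ref{eqcondition}) holds with $n+1-k$ in place of $w_0$. Then $D$ dominates $X$.
\end{prop}

\begin{proof}
We use $\tau$ to embed $F(D)$ in $\Kb$, and we let $G_1\subset G$ be the corresponding subgroup of index $k$. The morphism $x$ defines an element $x_1\in A(\Kb)_\QQ$, fixed by $G_1$ but not by $G$. The module that it generates is a quotient of $\QQ[G/G_1]$. Let $\Lambda$ be a nontrivial irreducible summand of this module, and let $y$ be the image of $x_1$ under an equivariant projection onto $\Lambda$. Then $y$ is nonzero and fixed by $G_1$, so
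\begin{equation}\label{eqsmallorbit}
|G\cdot y|\leq k<2c.
\end{equation}
Furthermore $r:=\dim\Lambda\leq k-1$. As the function $2w-g/w$ is increasing, Proposition \ref{propkey} applies to $\Lambda$ and provides a set $B$.

The span of the $a(p)$, $p\in\varphi^{-1}(B)$, is a quotient of the direct sum of a trivial module and of the modules $E_O$, where $O$ runs over the orbits of nonconstant points in $B$. We can thus identify $\Lambda$ with a submodule of one $E_O$. With $d:=|O|$, we have
$$c\leq d\leq r+\frac g{w_0},\qquad d<\deg L.$$
Let us check that
\begin{equation}\label{eqhalf}
r>d/2.
\end{equation}
We have $r+w_0=n\geq g-1$, and $w_0\geq2$ by (\ref{eqcondition}). If $r=1$, then $d\leq1+g/(g-2)<c$, which is impossible. So $r\geq2$, and $rw_0\geq2(n-2)\geq2g-6>g$. Hence $d\leq r+g/w_0<2r$.

Let $R\subset G_O$ be the normal subgroup generated by the reflections. It is nontrivial by Proposition \ref{propreflection}. A reflection either changes the sign of one vector $e_i$, or exchanges $e_i$ and $\pm e_j$ for one pair $i\neq j$. We join $i$ and $j$ by an edge when $G_O$ contains a reflection of the second kind. The connected components of this graph form a $G$-invariant partition of $O$ into $l$ blocks of the same size $m$. Accordingly,
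$$R=R_1\times\ldots\times R_l,$$
and the factors are conjugate in $G_O$. After changing the choice of the points $p_i$, the group $R_j$ contains the symmetric group of its block. It is then one of the Weyl groups $\mathfrak S_m$ ($m\geq2$), $W(D_m)$ ($m\geq2$) or $W(B_m)$ ($m\geq1$), acting on $\QQ^m$ in the usual way.

The space $E_O^R$ has dimension $l\leq d/2$ in the first case, and is zero in the other two. By (\ref{eqhalf}) and the irreducibility of $\Lambda$, we have $\Lambda^R=0$. Therefore
$$\Lambda\subset E_1\oplus\ldots\oplus E_l,$$
where $E_j$ is the span of the roots of $R_j$. Let $\kappa$ be the least cardinality of the $R_j$-orbit of a nonzero vector of $E_j$. Then $\kappa\geq\max\{m,2\}$ in all cases, and $\kappa\geq2m$ for $W(B_m)$ and for $W(D_m)$ with $m\geq4$.

Suppose that $y$ has nonzero components in exactly $h$ of the spaces $E_j$. Its $R$-orbit has at least $\kappa^h$ elements, all supported on the same $h$ blocks. As $G$ is transitive on the blocks, at least $l/h$ distinct supports occur in the $G$-orbit of $y$. Hence
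\begin{equation}\label{eqcount}
|G\cdot y|\geq\frac lh\,\kappa^h\geq l\kappa.
\end{equation}
If $m=1$, this gives $|G\cdot y|\geq2d\geq2c$. If $m\geq2$ and $l\geq2$, it gives $|G\cdot y|\geq d$, and $d\geq2c$ by Corollary \ref{coroblocks}. Both conclusions contradict (\ref{eqsmallorbit}). So $l=1$ and $m=d\geq c\geq5$. By (\ref{eqsmallorbit}) and (\ref{eqcount}) we have $\kappa<2m$, hence $R=\mathfrak S_d$, and $\Lambda=E_1$ is the standard representation.

The $\mathfrak S_d$-orbit of $y$ has fewer than $2d\leq\binom d2$ elements, so all the coordinates of $y$ but one are equal. In other words,
\begin{equation}\label{eqy}
y=\gamma\Big(e_i-\frac1d\sum_je_j\Big)
\end{equation}
for some $i$ and some $\gamma\in\QQ^*$. The group $G_O$ normalizes $\mathfrak S_d$, so it preserves the line spanned by $\sum e_j$, and it is equal to $\mathfrak S_d$ or to $\mathfrak S_d\times\{\pm1\}$. In the second case the orbit of $y$ would have $2d\geq2c$ elements. Thus $G_O=\mathfrak S_d$, and the stabilizer of $y$ in $G$ is the stabilizer of the point $p_i\in X(\Kb)$. This nonconstant point is therefore fixed by $G_1$, so it is a nonconstant morphism $D\rightarrow X$.
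\end{proof}

\begin{proof}[Proof of Theorem \ref{theoprym}]
Recall that if a curve dominates another one, its gonality is at least that of the latter. The upper bound in (\ref{eqmain}) is thus given by the image of the Abel-Prym map.

For the lower bound, let $D$ be the normalization of a curve in $P$ whose gonality $k$ is smaller than the left hand side of (\ref{eqmain}). Then $k<\gon(\widetilde C)\leq2c$, and
$$n+1-k=g+b-k>\frac{b+\sqrt{b^2+8g}}4.$$
The right hand side is the positive root of the polynomial $2w^2-bw-g$. The assumptions of Proposition \ref{propdominate} are therefore satisfied, and $D$ dominates $\widetilde C$. This contradicts $k<\gon(\widetilde C)$ and proves (\ref{eqmain}).

For $b=0$, the second term in the minimum is $g-\sqrt{g/2}$, and $\gon(\widetilde C)$ is $g$ or $g+1$ by the result of Aprodu and Farkas recalled in Remark \ref{remagon}. This proves (i). If $b\geq\sqrt g+4$, then
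$$(3b-8)^2-(b^2+8g)=8\big((b-2)(b-4)-g\big)>0,$$
so the second term in the minimum is larger than $g+2$. As $\gon(P)$ is an integer and $\gon(\widetilde C)\leq2c\leq g+3$, we get (ii).
\end{proof}

\section{Proof of Theorem \ref{theojac}}

We now place ourselves in case (J).

\begin{proof}[Proof of Theorem \ref{theojac}]
We replace $D$ by its normalization, and denote by $x:D\rightarrow J(C)$ the natural morphism. Let $\tau:D\rightarrow\PP^1$ have degree $k\leq g-\sqrt{g/2}$. Then $k<g\leq2c-2$. Moreover $g+1-k\geq1+\sqrt{g/2}$, so that
$$2(g+1-k)-\frac g{g+1-k}>2+\sqrt{2g}-\sqrt{2g}=2.$$
Proposition \ref{propdominate} thus applies, and we keep the notation of its proof. It remains to compare $x$ with the morphism $p_i:D\rightarrow C$ constructed there.

The nontrivial part of the module generated by $x_1$ has dimension at most $k-1<2(c-1)$. By Corollary \ref{corojac} it is irreducible, so it equals $\Lambda$. Hence $x_1-y$ belongs to $J(C)(F)_\QQ$.

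Next, we have $r=d-1$ and $w_0\geq2$, so Proposition \ref{propkey} gives
$$|B\setminus O|\leq\frac g{w_0}-2<c.$$
By (\ref{eqorbit}), the points of $B\setminus O$ are constant. It follows that $\Lambda$ is the image of the standard representation $E_1\subset E_O$ under the map $e_j\mapsto a(p_j)$. The endomorphisms of this representation are scalars, so the identification of $\Lambda$ with $E_1$ used above agrees with this one up to a rational factor. The sum $\sum_ja(p_j)$ is invariant under $G$, and (\ref{eqy}) becomes
$$x_1\equiv\gamma'\,a(p_i)\quad\text{modulo }J(C)(F)_\QQ$$
for some $\gamma'\in\QQ^*$. Clearing denominators and killing torsion, we find nonzero integers $n_1,\,n_2$ such that the morphism
$$n_1\,x-n_2\,p_i:D\rightarrow J(C)$$
is constant, where $C$ is embedded in $J(C)$ by an Abel-Jacobi map. Since $p_i:D\rightarrow C$ is surjective, the image of $n_1x$ is a translate of $[n_2](C)$.
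\end{proof}

Theorem \ref{theojac} has the following consequence for the connecting gonality, that is, the least gonality of an irreducible curve through two general points (see \cite{bdelu}).

\begin{coro}
The connecting gonality of a very general Jacobian of genus $g\geq7$ is larger than $g-\sqrt{g/2}$.
\end{coro}

\begin{proof}
If two points lie on an irreducible curve of gonality at most $g-\sqrt{g/2}$, their difference belongs by Theorem \ref{theojac} to one of the countably many surfaces $[n_1]^{-1}([n_2](C-C))$. These surfaces do not cover $J(C)$.
\end{proof}

\end{document}
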